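\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\cG}{\check G}
\newcommand{\Gad}{\check G_{\rm ad}}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\X}{\mathfrak X}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\vak}{{\bf 1}}
\newcommand{\eps}{\epsilon}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
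\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Gauge invariance at the critical level]{Gauge invariance of critical level modules for simply-laced affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{affine Lie algebras, critical level, opers, lattice vertex algebras, local geometric Langlands correspondence, Wakimoto modules}
\subjclass[2020]{Primary 17B69, Secondary 17B67, 22E57}

\begin{abstract}
For the affine Lie algebras $A_n^{(1)}$, $D_n^{(1)}$ and $E_n^{(1)}$ we prove a conjecture of Frenkel and Gaitsgory: the category of all smooth modules at the critical level with a given central character depends only on the local system underlying that character. The local system may have an arbitrary irregular singularity. The proof shows that, after tensoring with a lattice vertex algebra, these categories become categories of twisted modules for a single vertex algebra on which the Langlands dual group acts.
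\end{abstract}

\maketitle

\section{Introduction}

Smooth modules for an affine Lie algebra $\hg$ at the critical level are organized by their central characters. By a theorem of Feigin and Frenkel \cite{FF}, a central character $\chi$ is the same thing as an oper for the Langlands dual Lie algebra $\cg$, that is, a connection
$$ \nabla_\chi=\partial_z+p_{-1}+\sum_{i=1}^r \chi_i(z)p_i, \qquad \chi_i(z)\in \C((z)) $$
(see Section \ref{sec-opers} for the notation). Let $\cC_\chi$ be the category of all smooth $\hg$--modules at the critical level with central character $\chi$. Many different opers are gauge equivalent, and so define the same local system on the punctured disc.

Adamovi\'c \cite{A1}, \cite{A2} determined which Wakimoto modules for $A_1^{(1)}$ are irreducible. His criterion is written in terms of Schur polynomials, but it is gauge invariant: a Wakimoto module is reducible exactly when its local system is trivial (see Corollary \ref{cor-wak}). Frenkel and Gaitsgory conjectured that all of the representation theory is gauge invariant (cf. \cite[Introduction]{FG2}, \cite[Chapter 10]{F2}). In their approach to the local geometric Langlands correspondence, each local system should determine a category with an action of the loop group, and $\cC_\chi$ should be the category determined by $\nabla_\chi$. In particular, gauge equivalent opers should give equivalent categories. This is known for the subcategories of spherical modules \cite{FG3}, and for the subcategories of Iwahori integrable modules when the opers are nilpotent \cite{FG4}, \cite{BL}. For the whole category and opers without a pole, it follows from the localization theorem of Raskin and Yang \cite{R}, \cite{RY}.

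In this paper we prove the conjecture for all opers, when $\g$ is simply-laced. Let $G$ and $\cG$ be the simply connected groups with Lie algebras $\g$ and $\cg$. The Langlands dual of $G$ is the adjoint group $\Gad$. Let $F$ be the vertex algebra of an even unimodular lattice containing the root lattice of $\g$, chosen as in Section \ref{sec-lattice}. It is an integrable $\hg$--module of level one.

\begin{theorem} \label{main}
Let $\g$ be of type $A$, $D$ or $E$. Let $\chi,\chi'$ be opers on the punctured disc, and assume that $u\nabla_\chi u^{-1}=\nabla_{\chi'}$ for some $u\in \Gad(\C((z)))$. Then there is an equivalence of abelian categories
$$\Phi_u:\cC_\chi\longrightarrow \cC_{\chi'}$$
with the following properties.
\begin{itemize}
\item[(i)] There is a natural isomorphism $\Phi_u(M)\otimes F\cong M\otimes F$ of $\hg$--modules of level $1-h^\vee$.
\item[(ii)] $\Phi_u$ commutes with twisting by the loop group $G(\C((z)))$. For every connected closed subgroup $K\subset G[[t]]$ of finite codimension, $M$ is $K$--integrable if and only if $\Phi_u(M)$ is.
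\item[(iii)] $\Phi_{u'}\circ\Phi_u\cong \Phi_{u'u}$.
\end{itemize}
\end{theorem}

We obtain this from a structure theorem, which also constructs a category for every connection and works in families. Let $V$ be the universal affine vertex algebra at the critical level, and let $\R$ be the differential algebra obtained from the center of $V$ by adjoining a fundamental solution of the universal oper.

\begin{theorem} \label{main2}
Let $\g$ be of type $A$, $D$ or $E$. There is a vertex algebra $A$, with an algebraic action of $\cG$ by automorphisms, such that
$$ V\otimes F\cong (\R\otimes A)^{\cG}. $$
Let $S$ be any commutative $\C$--algebra. Every $\cg$--connection $\nabla$ with coefficients in $S((z))$ determines a category $\cT_\nabla$ of twisted $A$--modules. These categories are invariant under the gauge group $\cG(S((z)))$, and $\cT_{\nabla_\chi}$ is equivalent to $\cC_\chi$ for every oper $\chi$ with coefficients in $S((z))$.
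\end{theorem}

The proof uses several earlier ideas. Tensoring $V$ with free fields in order to expose its structure is the method of \cite{A1}, \cite{A2}. We use the critical level limit of the coset construction of \cite{GKO}, \cite{ACL}. It gives canonical lifts of central elements to nearby levels, so that the Hamiltonian flows of the center act on $V\otimes F$. This is a vertex algebra analog of the quantum coadjoint action \cite{DKP} and of Poisson orders \cite{BG}. The relation between these flows and gauge transformations is due to Drinfeld and Sokolov \cite{DS}, and it was applied at the critical level in \cite{BD}, \cite{FG1}. Vertex algebras with an action of the dual group, to be coupled to local systems, were proposed as Langlands duality kernels in \cite{CG}, \cite{FGa}. Their twisting by connections was studied in \cite{FL}. The algebra $A$ is a realization of that proposal.

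We do not prove the conjecture when $\g$ is not simply-laced. Remark \ref{rem-nsl} explains where the method stops.

\section{Lattice vertex algebras} \label{sec-lattice}

From now on $\g=\mathfrak n_-\oplus\h\oplus\mathfrak n$ is a simple Lie algebra of type $A$, $D$ or $E$, of rank $r$ and with exponents $d_1,\dots,d_r$. We write $Q$ for the root lattice, $\Delta_+$ for the positive roots, $\theta$ for the highest root and $\rho$ for the Weyl vector. Roots have square length $2$. A module for a vertex algebra always means a weak module. The translation operator is denoted by $\partial$, and $\partial^{(j)}=\partial^j/j!$. We write $\ch$ for the graded dimension and set $\varphi(q)=\prod_{n\ge1}(1-q^n)$.

Fix a positive definite even unimodular lattice $\Lambda\supset Q$ such that $\Lambda/Q$ is torsion free. One can take $E_8$ in type $E$, and $D_{8k}^+$ with $8k>r+1$ in types $A$ and $D$. Let $F=V_\Lambda$ be its vertex algebra. We need two known facts.

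\begin{itemize}
\item[(F1)] (\cite{FK}) The subalgebra $V_Q\subset F$ is the simple affine vertex algebra of $\g$ at level one. As a $\hg$--module, $F$ is a direct sum of graded irreducible integrable highest weight modules $L$. The character of such an $L$ is
$$q^{c}\varphi(q)^{-r}\sum_{\beta\in\nu+Q}e^\beta q^{(\beta,\beta)/2}$$
for some weight $\nu$ and number $c$. For $L=V_Q$ we have $\nu=0$ and $c=0$.
\item[(F2)] (\cite{D}, \cite{DLM}) Every $F$--module is a direct sum of copies of $F$.
\end{itemize}

Let $\h'$ be the orthogonal complement of $Q$ in $\C\otimes\Lambda$. We regard it as a space of Heisenberg vectors in $F$. These vectors commute with $V_Q$.

Let $V_\eps$ be the universal affine vertex algebra of $\g$ over $\C[\eps]$ at level $-h^\vee+\eps$. Set
$$V=V_\eps/\eps V_\eps,\qquad B_\eps=V_\eps\otimes F,\qquad B=V\otimes F.$$
A $V$--module is the same as a smooth $\hg$--module at the critical level. For $x\in\g$, let $x^{(1)}$ and $x^{(2)}$ be the corresponding currents in the two tensor factors, and put $J_x=x^{(1)}+x^{(2)}$. Unless stated otherwise, $\hg$ acts on $B_\eps$ and $B$ through the currents $J_x$.

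\begin{lemma} \label{morita}
The functor $M\mapsto M\otimes F$ is an equivalence from $V$--modules to $B$--modules.
\end{lemma}
\begin{proof}
The center of $F$ is $\C\vak$. By (F2), a $B$--module is therefore of the form $M\otimes F$, where $M$ is the space of vectors killed by all $b_{(n)}$ with $b\in F$ and $n\ge0$. The fields of $V$ commute with those of $F$. Hence they preserve $M$ and act on the first factor. The same argument applies to homomorphisms.
\end{proof}

Let $\z=V^{\g[t]}$ be the center of $V$. For the PBW filtration, $\gr V$ is the algebra $\C[\g[[t]]]$ of polynomial functions on $\g[[t]]$. We recall the first part of the Feigin--Frenkel theorem.

\begin{theorem}[\cite{FF}, \cite{F1}, \cite{F2}] \label{FF1}
We have $\gr\z=\C[\g[[t]]]^{G[[t]]}$. The algebra $\z$ is a polynomial algebra on generators $\partial^m v_i$, where $1\le i\le r$, $m\ge0$ and $\deg v_i=d_i+1$.
\end{theorem}

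The number of positive roots of height $n$ equals the number of $i$ with $d_i\ge n$. Therefore
\begin{equation} \label{chz}
\ch\z=\varphi(q)^{-r}\prod_{\alpha\in\Delta_+}(1-q^{(\rho,\alpha)}).
\end{equation}

\begin{lemma} \label{commutant}
$(V\otimes V_Q)^{\g[t]}=\z\otimes\vak$.
\end{lemma}
\begin{proof}
Use the PBW filtration on the first factor. The leading term of an invariant vector is a $G[[t]]$--equivariant polynomial map $\sigma:\g[[t]]\to V_Q$. If $y\in\h[[t]]$, then $\h[t]$ stabilizes $y$, and so it kills $\sigma(y)$. But $V_Q$ is the sum of the Fock modules with highest weights $\beta\in Q$. Hence $\sigma(y)\in\C\vak$.

Every $y\in\g[[t]]$ with $y(0)$ regular semisimple is $G[[t]]$--conjugate to an element of $\h[[t]]$. Such $y$ are dense, and $G[[t]]$ fixes $\vak$. Therefore $\sigma\in\C[\g[[t]]]^{G[[t]]}\otimes\vak$. By Theorem \ref{FF1} we can subtract an element of $\z\otimes\vak$ with the same leading term. Induction on the filtration degree finishes the proof.
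\end{proof}

Let $L\subset F$ be as in (F1), and let $\lambda\in\nu+Q$ be dominant. Denote by $N_\eps(L,\lambda)$ the space of vectors in $V_\eps\otimes L$ which have weight $\lambda$ and are killed by $\mathfrak n\oplus t\g[t]$. Let $N(L,\lambda)$ be its image in $B$. Since $B_\eps$ is free over $\C[\eps]$, we have
\begin{equation} \label{sat}
N_\eps(L,\lambda)\cap\eps B_\eps=\eps N_\eps(L,\lambda).
\end{equation}

\begin{lemma} \label{char}
We have
$$\ch N(L,\lambda)=\ch\z\cdot q^{c+(\lambda,\lambda)/2}\prod_{\alpha\in\Delta_+}\frac{1-q^{(\lambda+\rho,\alpha)}}{1-q^{(\rho,\alpha)}}.$$
In particular, $\ch N(L,\lambda)/\ch\z$ is a polynomial.
\end{lemma}
\begin{proof}
By (\ref{sat}), $\ch N(L,\lambda)$ is the graded rank of $N_\eps(L,\lambda)$. We may compute this rank after specializing $\eps$ to a sufficiently general irrational number. The Sugawara operator then acts on a highest weight vector of weight $\mu$ by $(\mu,\mu+2\rho)/(2+2\eps)$, and two such numbers never differ by a non-zero integer. As usual, it follows that Weyl modules are irreducible and that $V_\eps\otimes L$ is a direct sum of Weyl modules.

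The character of a Weyl module is the character of its top space times the character of $V$. So the required rank equals the graded multiplicity in $L$ of the irreducible $\g$--module with highest weight $\lambda$. By (F1) and the Weyl denominator formula, this multiplicity is
$$\frac{q^c}{\varphi(q)^{r}}\sum_{w\in W}\operatorname{sgn}(w)\,q^{|\lambda+\rho-w\rho|^2/2}
=\frac{q^{c+(\lambda,\lambda)/2}}{\varphi(q)^{r}}\prod_{\alpha\in\Delta_+}(1-q^{(\lambda+\rho,\alpha)}).$$
Now use (\ref{chz}). The last assertion holds because the product in the lemma is the principal specialization of a finite-dimensional character.
\end{proof}

The space $C_\eps=N_\eps(V_Q,0)$ is the commutant of the currents $J_x$ in $V_\eps\otimes V_Q$. It is a vertex subalgebra of $B_\eps$.

\begin{proposition} \label{lifts}
Reduction modulo $\eps$ gives an isomorphism $C_\eps/\eps C_\eps\cong\z$.
\end{proposition}
\begin{proof}
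The map is injective by (\ref{sat}). Its image lies in $\z$ by Lemma \ref{commutant}, and has the same character as $\z$ by Lemma \ref{char}.
\end{proof}

\section{Opers and Poisson modules} \label{sec-opers}

In this section we recall the Poisson structure on $\z$ and describe the graded modules on which its Hamiltonian flows act.

Let $\cg=\bigoplus_j\cg_j$ be the principal gradation. Let $p_{-1}\in\cg_{-1}$ and $p_1\in\cg_1$ be the nilpotent elements of a principal $\mathfrak{sl}_2$--triple. The space $\s=\ker\ad p_1$ has a basis $p_1,\dots,p_r$ with $p_i\in\cg_{d_i}$. For $f\in\z$ put $f(z)=e^{z\partial}f\in\z[[z]]$. The universal oper is
$$\nabla=\partial_z+\omega(z),\qquad \omega(z)=p_{-1}+\sum_i v_i(z)p_i.$$
The coefficients $v_{i,m}=\partial^{(m)}v_i$ of the series $v_i(z)$ freely generate $\z$. Fix a non-degenerate invariant form on $\cg$, and define the $\z$--module
$$\X=\{X\in\cg\otimes\z[[z]]\ \vert\ [\nabla,X]\in\s\otimes\z[[z]]\}.$$
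Here $[\nabla,X]=\partial_zX+[\omega(z),X]$.

\begin{lemma} \label{DSlemma}
\begin{itemize}
\item[(i)] The map $X\mapsto((X,p_1),\dots,(X,p_r))$ is a bijection $\X\to\z[[z]]^r$. Its inverse is a differential operator in $z$ whose coefficients have the form $Y(z)$ with $Y\in\cg\otimes\z$.
\item[(ii)] The map $X\mapsto([\nabla,X],X(0))$ is a bijection from $\X$ to the direct sum of $\s\otimes\z[[z]]$ and $\cg\otimes\z$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We have $\cg=\ker\ad p_{-1}\oplus[p_1,\cg]$ and $[p_1,\cg]=\s^\perp$. So the series $(X,p_i)$ prescribe the component of $X$ in $\ker\ad p_{-1}$. The $\cg_j$--component of $[\nabla,X]$ is $[p_{-1},X_{j+1}]$ plus a differential expression in the $X_k$ with $k\le j$. Since $\ad p_{-1}:[p_1,\cg]\to\cg/\s$ is bijective, the condition $X\in\X$ can be solved uniquely for the remaining components, in order of increasing $j$.

(ii) This is the existence and uniqueness of power series solutions of a linear differential equation.
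\end{proof}

For $f\in\z$ and $\phi\in\z[[z]]$, let $X(f,\phi)\in\X$ be determined by the variational derivatives
$$(X(f,\phi),p_i)=\sum_{m\ge0}(-\partial_z)^m\Big(\phi\cdot\frac{\partial f}{\partial(\partial^mv_i)}(z)\Big).$$
The Leibniz rule gives
\begin{equation} \label{rules}
\begin{aligned}
X(\partial f,\phi)&=-X(f,\partial_z\phi),\\
X(ff',\phi)&=X(f,\phi f'(z))+X(f',\phi f(z)).
\end{aligned}
\end{equation}
By Lemma \ref{DSlemma}(i), there are finitely many $Y_k\in\cg\otimes\z$, depending only on $f$, such that
\begin{equation} \label{local}
X(f,\phi)=\sum_k(\partial_z^{(k)}\phi)\,Y_k(z).
\end{equation}

For $f,f'\in\z$ and $n\ge0$, choose lifts $\hat f,\hat f'\in V_\eps$ and set
\begin{equation} \label{bracket}
f_{\{n\}}f'=\eps^{-1}\hat f_{(n)}\hat f'\ \bmod\eps.
\end{equation}
These operations make $\z$ a Poisson vertex algebra. The second part of the Feigin--Frenkel theorem identifies it with the Drinfeld--Sokolov algebra of \cite{DS}. We state the identification in the canonical gauge.

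\begin{theorem}[\cite{FF}, {\cite[Section 11]{F1}}, {\cite[Chapter 8]{F2}}] \label{FF2}
The generators $v_i$ and the form on $\cg$ can be chosen so that $f_{\{n\}}$ is the derivation of $\z$ given by
$$f_{\{n\}}\,\omega(z)=[\nabla,X(f,z^n)].$$
\end{theorem}

We fix this choice. It is the one used to identify central characters with opers.

A \emph{Poisson module} is a $\z$--module $M$ with operators $f_{\{n\}}$, for $f\in\z$ and $n\ge0$. They are linear in $f$, for fixed $f$ they kill any given vector when $n$ is large, and they satisfy
\begin{itemize}
\item[(P1)] $(\partial f)_{\{n\}}=-nf_{\{n-1\}}$,
\item[(P2)] $(ff')_{\{n\}}=\sum_{j\ge0}\big((\partial^{(j)}f')f_{\{n+j\}}+(\partial^{(j)}f)f'_{\{n+j\}}\big)$,
\item[(P3)] $[f_{\{n\}},f']$ is multiplication by $f_{\{n\}}f'$,
\item[(P4)] $[f_{\{m\}},f'_{\{n\}}]=\sum_j\binom mj(f_{\{j\}}f')_{\{m+n-j\}}$.
\end{itemize}
When $M$ is a vertex algebra containing $\z$ in its center, we also consider the condition
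\begin{itemize}
\item[(P5)] $[f_{\{m\}},Y(a,z)]=\sum_j\binom mj z^{m-j}\,Y(f_{\{j\}}a,z)$ for all $a\in M$.
\end{itemize}
The algebra $\z$ itself satisfies (P1)--(P5).

Let $\R=\z\otimes\C[\cG]$, and let $g\in\cG(\R)$ be the tautological point. We view $g$ as a matrix in a faithful representation. Extend $\partial$ to a derivation of $\R$ by
$$\partial g=-\omega(0)g.$$
Then $\R$ is a commutative vertex algebra, and $g(z)=e^{z\partial}g$ satisfies $\nabla g(z)=0$. The group $\cG$ acts on $\R$ by right translations, commuting with $\partial$, and $\R^{\cG}=\z$.

For $X\in\X$, define a derivation $\delta_X$ of $\R$ by
$$\delta_X\,\omega(z)=[\nabla,X],\qquad \delta_X\,g=-X(0)g.$$
It commutes with $\cG$. By Lemma \ref{DSlemma}(ii), the map $X\mapsto\delta_X$ is injective. We also have
\begin{equation} \label{gz}
\delta_X\,g(z)=-X\,g(z).
\end{equation}
Indeed, both sides solve the equation $\nabla y=-[\nabla,X]g(z)$, and they agree at $z=0$.

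\begin{lemma} \label{Rlemma}
The operators $f_{\{n\}}=\delta_{X(f,z^n)}$ make $\R$ a Poisson module satisfying {\rm(P5)}.
\end{lemma}
\begin{proof}
By (\ref{local}), a given element of $\R$ is killed by $f_{\{n\}}$ for large $n$. Properties (P1) and (P2) follow from (\ref{rules}), and (P3) follows from Theorem \ref{FF2}.

Since the $f_{\{m\}}$ are derivations, it suffices to check (P5) on generators. It holds on $\z$. By (\ref{local}) we have $f_{\{j\}}g=-Y_jg$. Then (\ref{gz}) gives
$$f_{\{m\}}g(z)=-\sum_j\binom mj z^{m-j}Y_j(z)g(z)=\sum_j\binom mj z^{m-j}(f_{\{j\}}g)(z),$$
which is (P5) for the entries of $g$.

It remains to prove (P4). By (\ref{gz}), we have $[\delta_X,\delta_{X'}]=\delta_{X''}$, where $X''=\delta_XX'-\delta_{X'}X+[X,X']$. For $\phi,\phi'\in\C[z]$, consider the derivation
$$[\delta_{X(f,\phi)},\delta_{X(f',\phi')}]-\sum_j\delta_{X(f_{\{j\}}f',\ \phi'\partial_z^{(j)}\phi)}=\delta_Z.$$
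We have to show that $Z=0$. Fix $f$, $f'$ and $\phi'$. By (\ref{local}) and (P5), $Z$ is a finite sum $\sum_k(\partial_z^k\phi)Z_k$, in which the $Z_k\in\cg\otimes\z[[z]]$ do not depend on $\phi$. As (P4) holds on $\z$, we have $[\nabla,Z]=0$ for every $\phi$. If $k$ is the largest index with $Z_k\ne0$, then $\phi\mapsto[\nabla,Z]$ is a differential operator with leading term $Z_k\partial_z^{k+1}$. Such an operator cannot kill all polynomials. Hence all $Z_k$ vanish.
\end{proof}

Let $M$ be a Poisson module and $X\in\X$. Write $(X,p_i)=\sum_n c_{i,n}z^n$ and define an operator on $M$ by
$$X_M=\sum_{i,n}c_{i,n}(v_i)_{\{n\}}.$$
The sum is finite on each vector. Note that $X_\R=\delta_X$, and that $[X_M,f]=\delta_Xf$ for $f\in\z$.

\begin{lemma} \label{universal}
\begin{itemize}
\item[(i)] $X(f,z^n)_M=f_{\{n\}}$.
\item[(ii)] If $[\delta_X,\delta_{X'}]=\delta_{X''}$ on $\R$, then $[X_M,X'_M]=X''_M$ on every Poisson module $M$.
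\end{itemize}
\end{lemma}
\begin{proof}
(i) For $\phi=\sum\phi_nz^n\in\z[[z]]$, put $f[\phi]=\sum\phi_nf_{\{n\}}$. By definition, $v_i[\phi]=X(v_i,\phi)_M$. Properties (P1) and (P2) say that $f[\phi]$ obeys the rules (\ref{rules}). Hence $f[\phi]=X(f,\phi)_M$ for all $f$.

(ii) Let $c_{i,m}$ and $c'_{j,n}$ be the coefficients of $X$ and $X'$. By (P3), the commutator $[X_M,X'_M]$ equals
$$\sum(\delta_Xc'_{j,n})(v_j)_{\{n\}}-\sum(\delta_{X'}c_{i,m})(v_i)_{\{m\}}+\sum c_{i,m}c'_{j,n}[(v_i)_{\{m\}},(v_j)_{\{n\}}].$$
By (P4) and (i), the last commutator is the action of an element of $\X$ which does not depend on $M$. By (\ref{local}), this element tends to zero $z$--adically as $m+n\to\infty$. So $[X_M,X'_M]=Z_M$ for some $Z\in\X$ independent of $M$. Taking $M=\R$, we get $Z=X''$.
\end{proof}

Using Lemma \ref{DSlemma}(ii), define elements $\xi_{i,m}$ and $\eta_x$ of $\X$, for $m\ge0$ and $x\in\cg$, by
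$$[\nabla,\xi_{i,m}]=z^mp_i,\quad \xi_{i,m}(0)=0;\qquad [\nabla,\eta_x]=0,\quad \eta_x(0)=x.$$
On $\R$ the element $\xi_{i,m}$ acts as $\partial/\partial v_{i,m}$, and $x\mapsto\eta_x$ is the left regular action of $\cg$ on $\C[\cG]$. Since $\xi_{i,m}$ is divisible by $z^{m+1}$, every element of $\X$ is a $z$--adically convergent $\z$--linear combination of the $\xi_{i,m}$ and the $\eta_x$.

Call a Poisson module \emph{graded} if it is a $\Z_{\ge0}$--graded $\z$--module and $f_{\{n\}}$ has degree $\deg f-n-1$ for homogeneous $f$. For such a module $M$, let $M^\circ$ be the joint kernel of the $\xi_{i,m}$. By (P3), the operators $f_{\{n\}}\otimes1+1\otimes f_{\{n\}}$ are well defined on $\R\otimes_\z M$. Let $H(M)\subset\R\otimes_\z M$ be their joint kernel.

\begin{proposition} \label{structure}
Let $M$ be a graded Poisson module.
\begin{itemize}
\item[(i)] $M=\z\otimes M^\circ$. The operators $\eta_x$ make $M^\circ$ a $\cg$--module, and $\cg_0$ preserves its gradation.
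\item[(ii)] Let $M^{\rm fin}$ be the sum of the finite-dimensional $\cg$--submodules of $M^\circ$. Then
$$H(M)\subset\C[\cG]\otimes M^\circ$$
consists of the functions $g\mapsto gm$ with $m\in M^{\rm fin}$. The multiplication map $\R\otimes H(M)\to\R\otimes_\z M$ is injective, and its image is $\R\otimes M^{\rm fin}$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Give $z$ degree $-1$ and $\cg_j$ degree $-j$. Then $\nabla$ is homogeneous of degree $1$, and if $X$ has degree $d$, so does $X_M$. Hence $\xi_{i,m}$ has degree $-(d_i+1+m)$, while $\eta_x$ has degree $0$ for $x\in\cg_0$.

By Lemma \ref{universal}(ii), the commutation relations among the $\xi_{i,m}$ and the $\eta_x$ on $\R$ also hold on $M$. So the $\xi_{i,m}$ commute with each other and with the $\eta_x$, and $[\eta_x,\eta_y]=\eta_{[x,y]}$. Moreover,
$$[\xi_{i,m},v_{j,n}]=\delta_{ij}\delta_{mn},\qquad[\eta_x,v_{j,n}]=0.$$
Thus the $\xi_{i,m}$ and $v_{i,m}$ generate a Heisenberg algebra, and its annihilation operators lower the degree. Since the gradation is bounded below, $M=\z\otimes M^\circ$ (cf. \cite[Lemma 9.13]{K}).

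(ii) By (i), we have $\R\otimes_\z M=\z\otimes\C[\cG]\otimes M^\circ$. By Lemma \ref{universal}(i), $H(M)$ is the joint kernel of the diagonal action of $\X$, and so it is the joint kernel of the $\xi_{i,m}$ and the $\eta_x$. Therefore $H(M)=(\C[\cG]\otimes M^\circ)^{\cg}$.

The values of an invariant function span a finite-dimensional $\cg$--submodule of $M^\circ$. As $\cG$ is simply connected, it acts on $M^{\rm fin}$, and the invariant functions are exactly the functions $g\mapsto gm$. Under the resulting identification $H(M)\cong M^{\rm fin}$, the multiplication map is the invertible operator $g$ on $\R\otimes M^{\rm fin}$.
\end{proof}

\section{The vertex algebra $A$}

We now make $B$ a Poisson module. For $f\in\z$, choose a lift $\tilde f\in C_\eps$, using Proposition \ref{lifts}. For $b\in B$, choose any lift $\tilde b\in B_\eps$. Since $f$ is central in $B$, we can define
\begin{equation} \label{action}
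f_{\{n\}}b=\eps^{-1}\tilde f_{(n)}\tilde b\ \bmod\eps\qquad(n\ge0).
\end{equation}

\begin{lemma} \label{Blemma}
Formula {\rm(\ref{action})} does not depend on the lifts. Together with the action $f\cdot b=f_{(-1)}b$, it makes $B$ a graded Poisson module satisfying {\rm(P5)}. The operators $f_{\{n\}}$ kill the currents $J_x$ and the space $\h'$. Each $N(L,\lambda)$ is a graded Poisson submodule.
\end{lemma}
\begin{proof}
Changing $\tilde b$ by $\eps b'$ changes the result by $f_{(n)}b'$, which is zero modulo $\eps$. By Proposition \ref{lifts}, $\tilde f$ can be changed only by $\eps\tilde f'$, where $\tilde f'\in C_\eps$ lifts some $f'\in\z$. This changes the result by $f'_{(n)}b=0$. So (\ref{action}) is well defined.

On $\z$ it agrees with (\ref{bracket}). Indeed, $\tilde f-\hat f\in\eps B_\eps$, and the non-negative modes of all vectors of $B$ kill $\z$.

Property (P1) is clear. For (P2), use the lift $\tilde f_{(-1)}\tilde f'$ of $ff'$ and the formula
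$$(\tilde f_{(-1)}\tilde f')_{(n)}=\sum_{j\ge0}\tilde f_{(-1-j)}\tilde f'_{(n+j)}+\sum_{j\ge0}\tilde f'_{(n-1-j)}\tilde f_{(j)}.$$
The terms of the second sum with $j<n$ are divisible by $\eps^2$, and the other terms give (P2).

Dividing the commutator formula for $[\tilde f_{(m)},Y(\tilde a,z)]$ by $\eps$, we get (P5). Property (P3) is a special case, because the non-negative modes of central elements vanish. By (\ref{sat}), the vector $\eps^{-1}\tilde f_{(j)}\tilde f'$ lies in $C_\eps$, and it lifts $f_{\{j\}}f'$. Dividing the commutator formula for $[\tilde f_{(m)},\tilde f'_{(n)}]$ by $\eps^2$, we get (P4).

Finally, $C_\eps$ commutes with the $J_x$ and with $\h'$, and its modes preserve $V_\eps\otimes L$. Hence its modes preserve $N_\eps(L,\lambda)$. The last assertion now follows from (\ref{sat}).
\end{proof}

The space $\widetilde B=\R\otimes_\z B$ is a vertex algebra. It is the quotient of $\R\otimes B$ by the ideal generated by the central elements $f\otimes\vak-1\otimes f$, $f\in\z$. By Lemmas \ref{Rlemma} and \ref{Blemma}, the diagonal operators $f_{\{n\}}$ on $\widetilde B$ satisfy (P5). Therefore their joint kernel
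$$A=H(B)$$
is a vertex subalgebra of $\widetilde B$. The action of $\cG$ on $\R$ induces an algebraic action on $A$ by automorphisms. The currents $J_x$ and the space $\h'$ lie in $A^{\cG}$.

\begin{theorem} \label{key}
Multiplication gives a $\cG$--equivariant isomorphism of vertex algebras $\R\otimes A\cong\R\otimes_\z B$. Consequently, there is an isomorphism
$$B\cong(\R\otimes A)^{\cG}$$
which is the identity on $\z$, on the currents $J_x$ and on $\h'$.
\end{theorem}
\begin{proof}
The map is a homomorphism because $\R$ is central, and it is injective by Proposition \ref{structure}(ii). Its image $I$ is a vertex subalgebra containing $\R$ and the $J_x$. We must show that $I$ contains $B$.

Let $N=N(L,\lambda)$. By Proposition \ref{structure}(i), $\ch N^\circ=\ch N/\ch\z$. So $N^\circ$ is finite-dimensional by Lemma \ref{char}. Hence $N^\circ\subset B^{\rm fin}$, and $N\subset I$.

For $x\in\g$, put
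$$a_x=x^{(1)}+h^\vee x^{(2)}\in B.$$
Its lift $x^{(1)}+(h^\vee-\eps)x^{(2)}$ is killed by $t\g[t]$. So for a highest root vector $e_\theta$ we have $a_{e_\theta}\in N(V_Q,\theta)\subset I$. Applying the zero modes of the currents $J_y$, we get $a_x\in I$ for all $x$. Since $h^\vee\ne1$, it follows that $I$ contains all $x^{(1)}$ and $x^{(2)}$. In particular, $I\supset V\otimes\vak$.

If $w$ is the highest weight vector of $L$ and $\lambda$ is its weight, then $\vak\otimes w\in N(L,\lambda)\subset I$. Applying the modes of the $x^{(2)}$, we get $\vak\otimes L\subset I$. By (F1), $I\supset\vak\otimes F$. Thus $I=\widetilde B$. The last assertion follows by taking invariants, since $\widetilde B^{\cG}=B$.
\end{proof}

\begin{remark}
The proof shows that $B^{\rm fin}=B^\circ$. Hence, as a $\hg$--module,
$$A\cong B^\circ\cong(V/\mathfrak mV)\otimes F,$$
where $\mathfrak m$ is the graded maximal ideal of $\z$. In particular, $\cG$ acts on this tensor product by $\hg$--automorphisms.
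\end{remark}

To pass from $\cG$ to $\Gad$, we need to know how the center of $\cG$ acts.

\begin{lemma} \label{center}
For every central element $c\in\cG$ there is $\mu\in\h'$ such that $c$ acts on $A$ as $\exp(2\pi i\mu_{(0)})$.
\end{lemma}
\begin{proof}
The automorphism $1\otimes c$ of $\R\otimes A$ restricts to an automorphism $\tau$ of $B$. By Proposition \ref{structure}(ii), $\tau$ is the $\z$--linear extension of the action of $c$ on $B^\circ$. Since $c\in\exp\cg_0$, the map $\tau$ preserves degrees and graded Poisson submodules. It fixes the $J_x$ and $\h'$.

By Lemma \ref{char}, the degree one part of $N(V_Q,\theta)$ is $\C a_{e_\theta}$. So there is a non-zero scalar $\zeta$ such that $\tau a_x=\zeta a_x$ for $x=e_\theta$, and therefore for all $x$. A direct calculation gives
$$(a_x)_{(0)}a_y=-h^\vee J_{[x,y]}+(1+h^\vee)a_{[x,y]}.$$
Applying $\tau$, we find $\zeta^2=1$ and $\zeta^2=\zeta$. Hence $\zeta=1$, and $\tau$ fixes $V\otimes V_Q$. It then fixes all Heisenberg vectors $\C\otimes\Lambda\subset F$.

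For $\beta\in\Lambda$, the vector $\vak\otimes e^\beta$ spans the subspace of $B$ of degree $(\beta,\beta)/2$ and of weight $\beta$ with respect to these Heisenberg vectors. So $\tau$ multiplies it by a scalar. These scalars form a character of $\Lambda$ which is trivial on $Q$. As $\Lambda/Q$ is free, the character equals $\beta\mapsto e^{2\pi i(\mu,\beta)}$ for some $\mu\in\h'$.

Thus $1\otimes c$ and $\exp(2\pi i\mu_{(0)})$ agree on $B$. Both are $\R$--linear, so by Theorem \ref{key} they agree on $\R\otimes A$.
\end{proof}

\section{Twisted modules and gauge transformations}

Let $S$ be a commutative $\C$--algebra. We regard $\K=S((z))$ as a commutative vertex algebra with derivation $\partial_z$. Suppose that $\K$ maps to the center of a vertex algebra $E$. We call an $E$--module \emph{$\K$--linear} if each $\phi=\sum s_nz^n\in\K$ acts by the field $\sum s_nz^n$. Here $s\in S$ acts by its own field, which is constant. For any vertex algebra $E'$, the formula
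$$Y(\phi\otimes a,z)=\phi(z)Y(a,z)$$
identifies $\K$--linear $\K\otimes E'$--modules with $E'$--modules that carry a commuting action of $S$.

An oper with coefficients in $\K$ is a homomorphism of differential algebras $\chi:\z\to\K$, with $\chi_i(z)=\chi(v_i)$. The category $\cC_\chi$ consists of the $V$--modules with a commuting action of $S$ such that $Y(f,z)=\chi(f)$ for all $f\in\z$. Put
$$B_\chi=\K\otimes_\z B.$$
By Lemma \ref{morita} and the preceding paragraph,
\begin{equation} \label{equiv}
M\mapsto M\otimes F\ \text{ identifies $\cC_\chi$ with the $\K$--linear $B_\chi$--modules.}
\end{equation}

In the rest of this section, $\nabla=\partial_z+\omega$ denotes an arbitrary connection with $\omega\in\cg\otimes\K$. Let $\R_\nabla$ be the algebra $\K\otimes\C[\cG]$, with the derivation which extends $\partial_z$ and satisfies $\partial g=-\omega g$. Define
$$A_\nabla=(\R_\nabla\otimes A)^{\cG}.$$
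Let $\cT_\nabla$ be the category of $\K$--linear $A_\nabla$--modules. We call its objects \emph{$\nabla$--twisted $A$--modules}. The next proposition and Theorem \ref{key} together prove Theorem \ref{main2}.

\begin{proposition} \label{descent}
\begin{itemize}
\item[(i)] For every oper $\chi$ there is an isomorphism $B_\chi\cong A_{\nabla_\chi}$. Hence $\cC_\chi$ is equivalent to $\cT_{\nabla_\chi}$.
\item[(ii)] Every $u\in\cG(\K)$ induces an isomorphism $\theta_u:A_{u\nabla u^{-1}}\to A_\nabla$, and $\theta_{u'u}=\theta_u\theta_{u'}$.
\end{itemize}
All these isomorphisms are the identity on $\K$, on the $J_x$ and on $\h'$.
\end{proposition}
\begin{proof}
(i) We have $\K\otimes_\z\R=\R_{\nabla_\chi}$. Since $\cG$ is reductive, taking invariants commutes with base change. So the isomorphism follows from Theorem \ref{key}, and the equivalence follows from (\ref{equiv}).

(ii) If $\nabla g=0$, then $(u\nabla u^{-1})(ug)=0$. Hence the substitution $g\mapsto ug$ is an isomorphism of differential $\K$--algebras $\R_{u\nabla u^{-1}}\to\R_\nabla$. It commutes with right translations. Tensor it with the identity of $A$ and take invariants.
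\end{proof}

We next describe the action of the loop group. The non-negative modes of the currents $J_x$ integrate to an action of $G[[t]]$ on $A$. Exponentiating the commutator formula, we get
\begin{equation} \label{conj}
\gamma(t)\,Y(a,w)\,\gamma(t)^{-1}=Y(\gamma(t+w)a,w)
\end{equation}
for points $\gamma(t)$ of $G[[t]]$ with coefficients in any commutative algebra.

For $\gamma\in G(\K)$, let $\alpha_\gamma$ be the operator by which $\gamma(z+t)\in G(\K[[t]])$ acts on $\K\otimes A$. In this vertex algebra we have $Y(\phi\otimes a,w)=\phi(z+w)Y(a,w)$. So (\ref{conj}) says that $\alpha_\gamma$ is an automorphism. It commutes with $\cG$, and it extends $\R_\nabla$--linearly to $\R_\nabla\otimes A$. Thus $\alpha_\gamma$ is an automorphism of $A_\nabla$, and it commutes with every $\theta_u$.

On $B_\chi$, the automorphism $\alpha_\gamma$ is the product of the automorphisms defined in the same way for $V$ and for $F$. Pulling back a $V$--module $M$ along the first of them is the usual twisting $M\mapsto M^\gamma$ by the action of $G(\K)$ on $\hg$.

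From now on $S=\C$.

\begin{proposition} \label{adjoint}
Every $u\in\Gad(\K)$ induces an isomorphism
$$\theta_u:A_{u\nabla u^{-1}}\to A_\nabla.$$
It is the identity on $\K$ and on the $J_x$, and it commutes with all $\alpha_\gamma$.
\end{proposition}
\begin{proof}
Let $n$ be the order of the center of $\cG$. Put $\K'=\C((z^{1/n}))$, and let $\sigma$ be its automorphism $z^{1/n}\mapsto e^{2\pi i/n}z^{1/n}$. The element $u$ lifts to $\tilde u\in\cG(\K')$, and $\sigma(\tilde u)=c\tilde u$ for a central element $c$. The construction of Proposition \ref{descent}(ii) gives an isomorphism
$$\theta_{\tilde u}:\K'\otimes_\K A_{u\nabla u^{-1}}\to\K'\otimes_\K A_\nabla,\qquad \sigma\theta_{\tilde u}\sigma^{-1}=\theta_{\tilde u}\theta_c.$$

An element of $A_\nabla$ is a function $s$ on $\cG$ with $s(gg')=g'^{-1}s(g)$. So $\theta_c$ is the action of $c^{-1}$ on the factor $A$. Choose $\mu\in\h'$ as in Lemma \ref{center}. Then $\theta_c=\exp(-2\pi i\mu_{(0)})$, and the eigenvalues of $\mu_{(0)}$ lie in $\frac1n\Z$. Consider Li's operator \cite{Li}
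$$\Delta(\mu)=z^{\mu_{(0)}}\exp\Big(\sum_{k\ge1}\frac{(-1)^{k-1}}{k}z^{-k}\mu_{(k)}\Big).$$
This is the action of the loop $(z+t)^\mu$. Formula (\ref{conj}) holds for the Heisenberg vectors $\h'$ as well, so $\Delta(\mu)$ is an automorphism of $\K'\otimes A$. As before, it induces an automorphism of $\K'\otimes_\K A_\nabla$ for every $\nabla$, and it commutes with $\theta_{\tilde u}$. It satisfies
$$\sigma\Delta(\mu)\sigma^{-1}=\exp(2\pi i\mu_{(0)})\Delta(\mu).$$
Therefore $\theta_u=\theta_{\tilde u}\Delta(\mu)$ commutes with $\sigma$, and it restricts to an isomorphism of the $\sigma$--invariants. The last assertion holds because $\mu$ commutes with the currents $J_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{descent}(i) and \ref{adjoint} give an isomorphism $\theta_u:B_{\chi'}\to B_\chi$ which is the identity on $\K$. Pullback along it is an equivalence between the categories of $\K$--linear modules. By (\ref{equiv}), we obtain an equivalence $\Phi_u:\cC_\chi\to\cC_{\chi'}$, characterized by
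$$\Phi_u(M)\otimes F=\theta_u^*(M\otimes F).$$

(i) This holds because $\theta_u$ fixes the currents $J_x$.

(ii) Let $\gamma\in G(\K)$. The twisted module $F^\gamma$ is an irreducible $F$--module. By (F2) there is an isomorphism $\iota_\gamma:F\to F^\gamma$, unique up to a scalar. Since $\theta_u$ commutes with $\alpha_\gamma$, we get
\begin{align*}
\Phi_u(M^\gamma)\otimes F&=\theta_u^*(M^\gamma\otimes F)\cong\theta_u^*\big((M\otimes F)^\gamma\big)\\
&=\big(\Phi_u(M)\otimes F\big)^\gamma\cong\Phi_u(M)^\gamma\otimes F.
\end{align*}
This gives a natural isomorphism $\Phi_u(M^\gamma)\cong\Phi_u(M)^\gamma$. Its construction uses $\iota_\gamma$ once and $\iota_\gamma^{-1}$ once, so it does not depend on the choice of $\iota_\gamma$. It is therefore compatible with products in $G(\K)$.

The module $F$ is $G[[t]]$--integrable, and $M\otimes\vak$ is a $\g[[t]]$--submodule of $M\otimes F$. So $M$ is $K$--integrable if and only if $M\otimes F$ is. The second assertion of (ii) now follows from (i).

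(iii) A different choice of $\tilde u$ and $\mu$ in Proposition \ref{adjoint} composes $\theta_u$ with an automorphism $\exp(2\pi i\mu'_{(0)})\Delta(\mu'')$, where $\mu',\mu''\in\h'$ and $(\mu'',\Lambda)\subset\Z$. This automorphism of $B_\chi$ acts only on the factor $\K\otimes F$, and the pullback of $F$ along it is isomorphic to $F$ by (F2). Hence $\Phi_u$ is independent of the choices up to isomorphism. Finally, $\Delta(\mu)\Delta(\mu')=\Delta(\mu+\mu')$, so $\theta_u\theta_{u'}$ is one of the possible choices for $\theta_{u'u}$.
\end{proof}

Frenkel and Zhu \cite{FZ} proved that every connection on the punctured disc is gauge equivalent to an oper. We obtain the following.

\begin{corollary}
The category $\cT_\nabla$, with its action of the loop group, depends up to equivalence only on the $\Gad$--local system defined by $\nabla$. It is equivalent to $\cC_\chi$ for every oper $\chi$ on this local system, and at least one such oper exists. The automorphism group of the local system acts on the set of isomorphism classes of irreducible modules in $\cC_\chi$.
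\end{corollary}

\begin{remark} \label{rem-nsl}
If $\g$ is not simply-laced, then the level one vacuum module contains $\h[t]$--invariant vectors other than the multiples of $\vak$. The proof of Lemma \ref{commutant} then fails, and we no longer know how to choose the lifts in {\rm(\ref{action})} canonically.
\end{remark}

\section{Wakimoto modules}

We return to $A_1^{(1)}$, for which $\Gad=PGL_2$. For $\psi\in\C((z))$, let $W_{-\psi}$ be the Wakimoto module in the notation of \cite{A2}. Its central character $\chi(\psi)$ is the oper
$$(\partial_z+\psi/2)(\partial_z-\psi/2)$$
(cf. \cite{F1}). Consider series of the form
\begin{equation} \label{form}
\psi(z)=\frac{\ell+1}{z}+\sum_{n\ge1}\psi_{-n}z^{n-1},\qquad\ell\in\Z.
\end{equation}
The Schur polynomials $S_k(-\psi)$ are defined by
$$\exp\Big(-\sum_{n\ge1}\psi_{-n}z^n/n\Big)=\sum_{k\in\Z}S_k(-\psi)z^k.$$
Thus $S_0=1$, and $S_k=0$ for $k<0$. The main theorem of \cite{A2} states that $W_{-\psi}$ is reducible if and only if $\psi$ has the form (\ref{form}) and $S_\ell(-\psi)=0$.

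\begin{corollary} \label{cor-wak}
\begin{itemize}
\item[(i)] $W_{-\psi}$ is reducible if and only if the local system of $\chi(\psi)$ is trivial. In this case $\cC_{\chi(\psi)}$ is equivalent to $\cC_{\chi(0)}$.
\item[(ii)] If $\psi$ has the form {\rm(\ref{form})} and $S_\ell(-\psi)\ne0$, then $\cC_{\chi(\psi)}$ is equivalent to $\cC_{\chi(1/z)}$.
\end{itemize}
\end{corollary}
\begin{proof}
The oper $\chi(\psi)$ is gauge equivalent to
$$\partial_z+\begin{pmatrix}\psi/2&0\\-1&-\psi/2\end{pmatrix}.$$
The rank one connection $\partial_z+\psi$ is a subquotient of its adjoint connection. So the local system can be trivial only if $\partial_z+\psi$ has a non-zero solution $y\in\C((z))$. This happens exactly when $\psi$ has the form (\ref{form}), and then we may take
$$y=z^{-\ell-1}\sum_kS_k(-\psi)z^k,\qquad\Res y=S_\ell(-\psi).$$
A diagonal gauge transformation in $PGL_2$ brings the connection to the form $\partial_z-y\,p_{-1}$. A unipotent one then brings it to $\partial_z-S_\ell(-\psi)z^{-1}p_{-1}$. This connection is trivial if and only if $S_\ell(-\psi)=0$, and all non-zero values of $S_\ell(-\psi)$ give conjugate connections. Now apply \cite{A2} and Theorem \ref{main}.
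\end{proof}

\begin{remark}
Let $\g$ be of type $A$, $D$ or $E$, and let $\chi$ be an oper whose local system is trivial. By \cite{FG3}, $\cC_\chi$ contains exactly one irreducible $G[[t]]$--integrable module $M_\chi$. Theorem \ref{main} shows that
$$M_\chi\otimes F\cong L(-h^\vee\Lambda_0)\otimes F$$
as $\hg$--modules, where $L(-h^\vee\Lambda_0)$ is the irreducible vacuum module. For $A_1^{(1)}$, the modules $M_\chi$ include the irreducible integrable submodules of reducible Wakimoto modules described in \cite{A2}.
\end{remark}

\end{document}
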